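\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\agr}{\mathrm{agr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{How the Characteristic Limits Total Degree Tests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The lines test estimates how well a function on $F_q^m$ agrees with a polynomial of degree $d$ by looking at a random line. Its error is known to be at most a power of $\rho=d/q$. We show that the best power valid over all finite fields is exactly $1/3$. In particular the Johnson bound $\sqrt\rho$ fails for this test, in every characteristic.

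We also locate the cause of the failure. In characteristic $p$ the error is $O(\sqrt\rho+\min\{1/p,\rho^{1/3}\})$, in any number of variables. So at a constant rate, a constant lower bound on the characteristic restores the Johnson bound, up to a constant factor. Explicit polynomials show that each of the three terms is needed.
\end{abstract}

\section{Introduction}

Let $F$ be a field of order $q$ and characteristic $p$. Let $d\ge1$, $m\ge2$ and $\rho=d/q$. For $f,G:F^m\to F$ write $\agr(f,G)=\Pr_v[f(v)=G(v)]$. Let $\agr(f)$ be the maximum of $\agr(f,G)$ over polynomials $G$ of total degree at most $d$.

\begin{definition}
A \emph{table} gives a polynomial $P_\ell$ of degree at most $d$ on each line $\ell\subset F^m$. A \emph{flag} is a pair $(v,\ell)$ with $v\in\ell$. It is \emph{accepted} if $P_\ell(v)=f(v)$. The \emph{lines test} examines a uniformly random flag. Let $\loc(f)$ be its largest acceptance probability over all tables.
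\end{definition}

Clearly $\loc(f)\ge\agr(f)$. The quality of the test is measured by the gap in the other direction.

\begin{definition}
The \emph{error} of the test is $\Delta(q,d)=\sup_{m,f}\,(\loc(f)-\agr(f))$.
\end{definition}

The test is due to Rubinfeld and Sudan \cite{RS}. Friedl and Sudan \cite{FS} studied how small the field can be, and how much rejection the analysis can tolerate. They found that the answer to the first question depends on $p$. For the second they allowed rejection probability up to $1/8-\epsilon$ when $q\ge c_\epsilon d$.

Arora and Sudan \cite{AS} reached small acceptance probabilities when $q$ is polynomially larger than $d$. Harsha, Kumar, Saptharishi and Sudan \cite{HKSS} proved $\Delta=O(\rho^\tau)$ for some small $\tau>0$, and asked for the optimal trade-off. Kominers, Thaler and Zheng \cite{KTZ} proved soundness above a threshold of order $\rho^{1/3}$. We quote this last result from memory. The cubic upper bound should be credited to them, although nothing below relies on their proof.

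We show that the optimal trade-off, like the smallest field size, is sensitive to the characteristic.

\subsection{Limits of the test}

\begin{theorem}\label{lower}
Let $r$ be a power of $p$.
\begin{enumerate}
\item[(a)] Let $q=r^3$ and $1\le d<r$. The function
\[ f=(x_1^r-x_1^{r^2})^{r-1}\,x_2^{\,r} \]
has $\loc(f)\ge 1/r-3/r^2$ and $\agr(f)\le 2/r^2$.
\item[(b)] Let $q=r^s$ with $s\ge2$, let $d=q/r^2+1$, and let $m\ge4$. The function $f=x_3x_1^{q/r}+x_4x_2^{q/r}$ has $\loc(f)\ge1/r$ and $\agr(f)\le3/r^2$.
\item[(c)] Let $q=r^s$ with $s\ge3$, and let $d=q/r^3$. Let $H$ be the set of directions $h$ for which $h_2/h_1$ is a nonzero $(r-1)$th power. The function $f=x_1^{q/r}+x_2^{q/r^2}$ has agreement at least $1/r$ with a degree $d$ polynomial on every line with direction in $H$, but $\agr(f)\le1/r^2$.
\end{enumerate}
\end{theorem}

Part (a) gives error of order $q^{-1/3}$. This is much larger than $\sqrt\rho$ whenever $d=o(q^{1/3})$. Part (b) gives error of order $\sqrt\rho$ at constant rates.

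Part (c) bears on derandomized tests \cite{BSVW,HKKSS}. The set $H$ is closed under nonzero scalars, and no hyperplane through the origin contains more than an $r/q$ fraction of it. So $H$ has very small bias. Hence no analysis that applies to all small-bias sets of directions can beat $\rho^{1/3}$, even at constant rate.

\subsection{Soundness in characteristic $p$}

Put
\[ \theta=\sqrt\rho+\min\{1/p,\ \rho^{1/3}\}. \]

\begin{theorem}\label{upper}
There is an absolute constant $C$ such that $\Delta(q,d)\le C\theta$ for all $q$ and $d$.
\end{theorem}

The statement covers every finite field. Our concern is with extension fields, where the Frobenius map produces the examples above. There the theorem improves on the cubic bound as soon as $p$ is much larger than $\rho^{-1/3}$, however large $q$ is. The two theorems together determine the error in the following cases.

\begin{corollary}\label{tight}
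Let $r$ and $p$ be at least $7$ where they appear below. The implied constants are absolute.
\begin{enumerate}
\item $\Delta(r^3,1)=\Theta(1/r)$ for every prime power $r$. So in any fixed characteristic, a bound $\Delta=O(\rho^\tau)$ holds for all $q$ and $d$ if and only if $\tau\le1/3$.
\item $\Delta(p^3,d)=\Theta(1/p)$ for all $1\le d<p$.
\item $\Delta(p^s,p^{s-2}+1)=\Theta(1/p)$ for all $s\ge2$.
\end{enumerate}
\end{corollary}

The bounds do not meet everywhere. For fixed $p$ and large $d$ they leave a gap between $\sqrt\rho$ and $\rho^{1/3}$, which we have not closed.

\subsection{An application}

The polynomial-line code encodes a polynomial by its table, with one symbol per line. Its relative distance is at least $1-\rho$. Test a table by picking a random point and two independent lines through it, and comparing their values at the point.

\begin{corollary}\label{ltc}
There is an absolute $C'$ such that a table rejected with probability less than $1/2-C'\theta$ is at relative distance less than $(1-\rho)/2$ from a codeword.
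\end{corollary}

In the terminology of \cite{FS}, the code is $(2,1/2-\epsilon)$-locally testable once $q\ge O(d/\epsilon^2)$ and $p\ge O(1/\epsilon)$, for suitable constants. It is noted there that no code can do better than $1/2$. Approaching $1/2$ already follows from \cite{AS,HKSS}; what is gained here is the field size.

\section{Functions that Deceive the Test}

Let $\Tr:F\to F_r$ be the trace. Example (a) comes from a linear set in the sense of finite geometry \cite{Pol}. Examples (b) and (c) use subspace polynomials, as in the list decoding lower bound of \cite{BKR}.

\begin{proof}[Proof of Theorem~\ref{lower}(a)]
Write $x=x_1$, $y=x_2$ and $\lambda(x)=x^r-x^{r^2}$. Then $\lambda(x)=0$ exactly when $x\in F_r$. Fix all coordinates except $y$, with $x\notin F_r$. Then $f$ has degree $r>d$ in $y$, so it agrees with a given degree $d$ polynomial at no more than $r$ values of $y$. Hence $\agr(f)\le r/q+r/q=2/r^2$.

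Let $T=\ker\Tr$ and $U=T\times T$, a space of dimension $4$ over $F_r$. Direct computation gives $\Tr(\lambda(x))=\Tr(x\lambda(x))=0$. For $x\notin F_r$ these two equations define a one-dimensional $F_r$-space. So if $(u,v)\in U$ has $F_r$-independent entries and $x=v/u$, then $u\in F_r^*\lambda(x)$, and $u^{r-1}=\lambda(x)^{r-1}$.

Take a line on which $x$ is not constant, so that $y=\alpha x+\beta$ on it. At the point $x=v/u$ we have
\[ u\cdot f=(uy)^r=(\alpha v+\beta u)^r=:L(u,v). \]
The map $L:U\to F$ is $F_r$-linear. If $L$ is an $F$-linear combination of $u$ and $v$, then $f$ agrees with an affine function at all $x\notin F_r$.

Otherwise $u,v,L$ span over $F$ a subspace of $F_r$-dimension $9$ in the $12$-dimensional space $\mathrm{Hom}_{F_r}(U,F)$. The $F_r$-valued maps form a subspace of dimension $4$. So some nonzero
\[ \xi=au+bv+cL \qquad (a,b,c\in F) \]
takes values in $F_r$. Here $c\ne0$, because a nonzero form $au+bv$ takes at least $r^2$ values on $U$. Thus $f=-(a+bx)/c$ at $x=v/u$, whenever $(u,v)\in\ker\xi$ has independent entries.

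The pairs with dependent entries are the zeros of the $2\times2$ determinant on $U$. This quadratic form does not vanish identically on a hyperplane, so $\ker\xi$ contains at most $2r^2$ such pairs. Each $x$ arises from at most $r-1$ pairs. We get at least $r^2-2r$ points of agreement. Since $x$ is nonconstant on at least a $1-1/q$ fraction of lines, $\loc(f)\ge1/r-3/r^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}(b)]
On a line with parameter $t$ we have $f=A(t)+B(t)t^{q/r}$, with $A$ and $B$ affine. Where $\Tr(t)=0$, we have $t^{q/r}=-(t+t^r+\dots+t^{q/r^2})$. Hence $\loc(f)\ge1/r$.

Let $\deg G\le d$, and regard $G-f$ as a polynomial in $x_3,x_4$. It can be zero only if $x_1^{q/r}=g_1$ and $x_2^{q/r}=g_2$, where $g_1,g_2$ are the coefficients of $x_3,x_4$ in $G$. These have degree less than $q/r$. By B\'ezout's theorem in $x_1,x_2$, both equations hold with probability at most $1/r^2$. So $\agr(f,G)\le 1/r^2+d/q\le3/r^2$.
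\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}(c)]
For $h\in H$, choose $u$ with $u^{r(r-1)}=h_2/h_1$, and put $v=h_1/u^r$. Then $h_1=u^rv$ and $h_2=u^{r^2}v$, so
\[ f(a+th)-f(a)=u(vt)^{q/r}+u(vt)^{q/r^2}=u\,\Tr(vt)-u\sum_{i=0}^{s-3}(vt)^{r^i}. \]
The last sum has degree $d$, and $\Tr(vt)=0$ for a $1/r$ fraction of $t$. Finally, $f$ has degree $q/r^2>d$ in $x_2$, which gives $\agr(f)\le1/r^2$.
\end{proof}

\section{Soundness of the Lines Test}

From now on $f$ may be a partial function. Points outside its domain never agree and are never accepted. All polynomials called $G$ have degree at most $d$. Fix $\eta=40\theta$.

\begin{lemma}\label{sample}
Let $G_1,\dots,G_L$ be distinct, with $L\le2\eta/\rho$, and let $\alpha_i=\agr(f,G_i)$. Suppose some lines carry a label $i(\ell)$ with $P_\ell=G_{i(\ell)}|_\ell$. The probability that a random flag is accepted and has a labelled line is at most $\E_\ell[\alpha_{i(\ell)}]+2\eta$, where unlabelled lines contribute $0$ to the expectation.
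\end{lemma}

\begin{proof}
Two of the $G_i$ agree on at most a $\rho$ fraction of points. By inclusion and exclusion,
\begin{equation}\label{bonf}
\sum_i\alpha_i\le1+L^2\rho/2 .
\end{equation}
The agreement of $f$ with $G_i$ on a random line has mean $\alpha_i$ and variance at most $\alpha_i/q$. So the largest deviation over $i$ has expectation at most
\[ \Big(\sum_i\alpha_i/q\Big)^{1/2}\le q^{-1/2}+\sqrt2\,\eta\le2\eta. \qedhere \]
\end{proof}

The main lemma concerns two variables.

\begin{lemma}\label{main}
Let $m=2$ and fix a table. There is a list of at most $2\eta/\rho$ polynomials, each having agreement at least $\eta$ with $f$, and an assignment of list members $G_v$ to some of the points $v$, with the following property. Call an accepted flag $(v,\ell)$ \emph{bad} unless $G_v$ is defined and $P_\ell=G_v|_\ell$. Then at most a $100\eta$ fraction of all flags are bad.
\end{lemma}

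By Lemma~\ref{sample}, it follows that in two variables
\begin{equation}\label{plane}
\agr(f)\ge\loc(f)-102\eta .
\end{equation}
Lemma~\ref{main} is proved in Section~\ref{mainproof}. We first pass to $m$ variables. As in \cite{AS,HKSS}, we use one point as advice and reduce to a test that almost always accepts. For that case we quote the theorem of \cite{FS}, in the form proved in \cite{HKSS}.

\begin{theorem}[\cite{FS,HKSS}]\label{low}
There is a constant $C_0$ such that the following holds when $q>C_0d$. If a total function and a table are rejected with probability at most $\delta<0.01$, then the function differs from a degree $d$ polynomial on at most a $4\delta$ fraction of points.
\end{theorem}

\begin{lemma}\label{lift}
There is an absolute constant $K$ such that $\loc(f)\ge K\eta$ implies $\agr(f)\ge\eta/2$, for every $m$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a small absolute constant and $K=200/\gamma$. The hypothesis forces $K\eta\le1$, so $q/d$ is large. Fix a table accepted with probability $\epsilon\ge K\eta$, and apply Lemma~\ref{main} in every plane $\pi$. Write $G_v^\pi$ for the assigned polynomials.

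Let $\alpha(v)$ be the fraction of lines through $v$ that are accepted at $v$. Let $\beta(v)$ be the probability that $(v,\ell)$ is bad in $\pi$, for random $\pi\supset\ell\ni v$. Then $\E\alpha=\epsilon$ and $\E\beta\le100\eta$. So some point $o$ has $\alpha(o)\ge\epsilon/2+\beta(o)\epsilon/(200\eta)$. In particular $\alpha(o)\ge100\eta/\gamma$ and $\beta(o)\le\gamma\alpha(o)$.

Let $S$ be the union of the lines accepted at $o$, with $o$ removed. Its density $\sigma$ is at least $\alpha(o)/2$. Define $g$ on $S$ by $g(v)=P_\ell(v)$, where $\ell$ joins $o$ to $v$. For a line $\lambda\not\ni o$, let $\pi$ be the plane spanned by $\lambda$ and $o$, and put $H_\lambda=G_o^\pi|_\lambda$. Put $H_\lambda=0$ if $G_o^\pi$ is undefined or if $o\in\lambda$.

If $o\notin\lambda$, then $H_\lambda$ can differ from $g$ only at points lying on bad lines through $o$. So for a random $\lambda$, the expected fraction of its points that lie in $S$ and have $H_\lambda\ne g$ is $O(\gamma\sigma)$. By Chebyshev's inequality, $|S\cap\lambda|\ge\sigma q/2$ with probability $1-O(\gamma)$.

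Apply (\ref{plane}) to $g$ and the table $H$ in each plane $\pi$. This gives a polynomial $G_\pi$. On average over $\pi$, it differs from $g$ on an $O(\gamma\sigma)+102\eta=O(\gamma\sigma)$ fraction of the plane, counting only points of $S$.

Now take a random $\lambda\subset\pi$. With probability $1-O(\gamma)$ we have $|S\cap\lambda|\ge\sigma q/2$, and each of $H_\lambda$ and $G_\pi$ differs from $g$ at no more than $\sigma q/10$ of these points. They then agree at more than $d$ points, so $H_\lambda=G_\pi|_\lambda$.

Two random lines $\lambda,\lambda'$ through a random point $v$ span a random plane, unless they coincide. Hence $H_\lambda(v)=H_{\lambda'}(v)$ with probability $1-O(\gamma)$. So the table $H$ and its plurality function are rejected with probability $O(\gamma)$. By Theorem~\ref{low} and Markov's inequality, one polynomial $G$ satisfies $G|_\lambda=H_\lambda$ for a $1-O(\gamma)$ fraction of lines.

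With probability $1-O(\gamma)$, a line $\lambda$ also contains a point of $S$ on a line through $o$ that is not bad, so that $G_o^\pi$ is defined. Distinct polynomials on a plane coincide on at most $d$ lines. Therefore $G|_\pi=G_o^\pi$ for at least $3/4$ of the planes through $o$. On each of these planes $G$ has agreement at least $\eta$ with $f$. The planes through $o$ cover the other points uniformly, so $\agr(f,G)\ge\eta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
We may assume $\eta\le1$. Let $G_1,\dots,G_L$ be all the polynomials with $\alpha_i=\agr(f,G_i)\ge\eta/2$. Since $\eta^2\ge1600\rho$, inequality (\ref{bonf}) rules out $\lceil4/\eta\rceil$ such polynomials. So $L\le4/\eta\le2\eta/\rho$.

Let $f'$ be the restriction of $f$ to the points where it differs from every $G_i$. Then $\agr(f')<\eta/2$, so $\loc(f')<K\eta$ by Lemma~\ref{lift}.

Fix a table, and label each line by the least $i$ with $P_\ell=G_i|_\ell$, if there is one. On an unlabelled line, at most $Ld\le\eta q$ accepted points lie outside the domain of $f'$. By Lemma~\ref{sample},
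\begin{equation}\label{list}
\Pr[\text{accept}]\le\E_\ell[\alpha_{i(\ell)}]+(K+3)\eta .
\end{equation}
The expectation is at most $\agr(f)$.
\end{proof}

\subsection{Proof of the Main Lemma}\label{mainproof}

The plan is to interpolate a polynomial in the point, the value and the slope of the line. Allowing the slope as a variable makes interpolation possible down to the Johnson bound. The resulting hypersurface must then have contact of high order with the table in the slope direction. We show that this is impossible for factors that involve the slope, unless they are $M$th powers in it for a large power $M$ of $p$. The term $1/p$ comes from this exception.

Interpolation with a parameter is used for proximity gaps in \cite{BCIKS}. We recall contact multiplicities being used for incidence bounds in work of Lewko \cite{Lew}. Step 4 adapts the pencil lemma of \cite{HKSS}.

We use B\'ezout's theorem in bidegree form: coprime polynomials in two variables, of bidegrees at most $(k_1,n_1)$ and $(k_2,n_2)$, have total intersection multiplicity at most $k_1n_2+k_2n_1$. The first lemma counts tangencies of a plane curve that may have repeated components.

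\begin{lemma}\label{tangent}
Let $W\in F[z,w]$ be nonzero, with $\deg_zW\le k$ and $\deg_wW\le n$, where $k\ge1$ and $n<p$. Let $X$ be a set of points $(z_0,w_0)$ with distinct second coordinates, for each of which $W(z_0,\cdot)$ is a nonzero polynomial. Then there are weights $\tau\ge0$ on $X$, of total at most $5kn$, such that the following hold at each point of $X$. Write $\zeta=z-z_0$ and $\delta=w-w_0$.
\begin{enumerate}
\item[(i)] $W(z_0,\cdot)$ vanishes at $w_0$ to order at most $\tau+k$.
\item[(ii)] Let $e$ be the order of vanishing of $W(\cdot,w_0)$ at $z_0$, and suppose $1\le e\le\infty$. If $\delta^\nu$ divides the coefficient of $\zeta^j$ in $W$ for every $j<e$, then $\nu\le\tau+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\overline F$ write $W=V(z)\prod_iW_i^{e_i}$, with distinct irreducible $W_i$ that involve $w$. Since $n<p$, no $e_i$ is divisible by $p$, and $W_i$ is coprime to $W_i'=\partial_wW_i$. Let $I$ denote intersection multiplicity at the given point. Let $\mu$ be the multiplicity of $w-w_0$ as a factor of $W$. Put
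\[ \tau=\mu+\sum_ie_i\,I(W_i,W_i')+\sum_{i\ne j}I(W_i,W_j). \]
Summed over $X$, the three terms contribute at most $n$, $2kn$ and $2kn$.

For (i), let $o_i$ be the order of $W_i(z_0,\cdot)$ at $w_0$. The order in question is $\sum e_io_i$, and $I(W_i,W_i')\ge o_i-1$. Every $W_i$ through the point, other than $w-w_0$, involves $z$. So the $e_i$ with $o_i\ge1$ sum to at most $\mu+k$. This gives (i).

For (ii), if $e=\infty$ then $\nu\le\mu$. Otherwise assume $\nu\ge2$. In $\overline F[[\zeta,\delta]]$ we have $W\equiv\zeta^eU\pmod{\delta^\nu}$ for a unit $U$. Put
\[ \widetilde W=\prod_iW_i,\qquad T=\sum_ie_iW_i'\prod_{j\ne i}W_j , \]
so that $\widetilde W\,\partial_wW=WT$. Reducing modulo $\delta^{\nu-1}$ gives $\zeta^e(\widetilde W\partial_wU-UT)\equiv0$. Hence $T\in(\widetilde W,\delta^{\nu-1})$. Since $\widetilde W$ vanishes at the point and is not divisible by $\delta$, we get $I(\widetilde W,T)\ge\nu-1$. On the other hand,
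\[ I(\widetilde W,T)=\sum_i\Big(I(W_i,W_i')+\sum_{j\ne i}I(W_i,W_j)\Big)\le\tau. \qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{main}]
We may assume $\eta<1/100$, since otherwise the empty list works. Put
\[ D=\lfloor\eta q\rfloor,\qquad k=\lfloor D/d\rfloor,\qquad b=\lfloor4dq^2/D^2\rfloor . \]
From $\eta\ge40\sqrt\rho$ we get
\begin{equation}\label{par}
D,\,b\le q/100,\qquad D^2\ge400q,\qquad 1\le k\le D,\qquad kbq\le4q^3/D\le Dq^2/100 .
\end{equation}
Discard the $q^2$ flags on vertical lines. Write any other line as $y=h_\ell x+c_\ell$, and regard $P_\ell$ as a polynomial in $x$.

Given $Q\in F[x,y,z,h]$, substitute $y=hx+c$. Let $\wt Q$ be the degree of the result when $x$ has weight $1$, $z$ has weight $d$, and $h,c$ have weight $0$. Let $\hgt Q$ be its total degree in $h,c$. Both are additive under products. The degrees of $Q$ in $h$ and in $y$ are at most $\hgt Q$. If $Q$ does not involve $h$, then $\wt Q$ is its $(1,1,d)$-weighted degree.

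Let $\partial_h^{(j)}$ and $\partial_z^{(j)}$ be Hasse derivatives in the variables $x,y,z,h$. Shifting $h$ by $\delta$ with $y$ fixed shifts $c$ by $-\delta x$. So $\partial_h^{(j)}$ raises $\wt$ by at most $j$ and does not raise $\hgt$. The operator $\partial_z^{(j)}$ raises neither.

Say that $Q$ \emph{vanishes along} $\ell$ if $Q(x,h_\ell x+c_\ell,P_\ell(x),h_\ell)$ is the zero polynomial. This polynomial has degree at most $\wt Q$. Say that $Q$ is \emph{full} at $(v,z_0)\in F^2\times F$ if $Q(v,z_0,h)$ is the zero polynomial in $h$. Fullness is inherited by every $\partial_h^{(j)}Q$. This gives the following principle.

\begin{quote}
\textbf{Contact.} If $Q$ is full at $(v,P_\ell(v))$ for $a$ points $v\in\ell$, then $\partial_h^{(j)}Q$ vanishes along $\ell$ for all $j<a-\wt Q$.
\end{quote}

\paragraph{Step 1: interpolation.}
At least $\frac{D^2}{2d}\binom{b+2}2$ monomials in $x,z,h,c$ have $\wt\le D$ and $\hgt\le b$. This number exceeds $q^2(b+1)$. Fullness at one point imposes at most $b+1$ linear conditions. So some nonzero $Q_0$ with $\wt Q_0\le D$, $\hgt Q_0\le b$ and $\deg_zQ_0\le k$ is full at $(v,f(v))$ for every $v$ in the domain of $f$.

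We replace $Q_0$ by a derivative $Q$, in one of two ways.
\begin{itemize}
\item If $\rho^{1/3}\le1/p$, then $\eta\ge40\rho^{1/3}$, and so $b\le D$. Let $Q$ be the leading coefficient of $Q_0$ in $h$. It is a derivative of order at most $D$ and does not involve $h$. Put $M=1$ and $n=0$.
\item Otherwise $\eta\ge40/p$. Put $M=q/p\le D$ and $n=\lfloor b/M\rfloor<p$. Write $Q_0=\sum_{j<M}h^jQ_j'$, with each $Q_j'$ a polynomial in $x,y,z,h^M$. Take the largest $j$ with $Q_j'\ne0$, and put $Q=Q_j'=\partial_h^{(j)}Q_0$.
\end{itemize}
In both cases $Q$ is a nonzero polynomial in $x,y,z$ and $w=h^M$, of degree at most $n<p$ in $w$. It has $\wt Q\le2D$, $\hgt Q\le b$ and $\deg_zQ\le k$, and it is full at every $(v,f(v))$.

Write $Q=A\cdot R$, where $A\in F[x,y,z]$ is the greatest common divisor of the coefficients of $Q$ as a polynomial in $w$. Let $S$ be the set of $v$ such that $R$ is full at $(v,f(v))$. At every other point of the domain, $A(v,f(v))=0$.

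Steps 2 and 3 show that at most $5Dq^2$ accepted flags have their point in $S$. If $R$ is constant then $S$ is empty. So we assume that we are in the second case above.

\paragraph{Step 2: counting tangencies.}
Call $\ell$ \emph{special} if $R$ is full at $(v,P_\ell(v))$ for more than $b+2D$ points $v\in\ell$. By Contact, all $h$-derivatives of $R$ then vanish along $\ell$. So $(h_\ell x+c_\ell,P_\ell(x))$ is a common zero, in $F(x)^2$, of the coefficients of $R$ in $w$. These coefficients have no common factor in $F(x)[y,z]$, and they have bidegree at most $(b,k)$. Applying B\'ezout's theorem to two generic combinations of them, there are at most $2kb$ special lines. By (\ref{par}) they carry at most $Dq^2/50$ flags.

For a line that is not special, let $e(\ell)$ be the least $j$ such that $\partial_z^{(j)}R$ does not vanish along $\ell$, or $\infty$ if there is none. Call a flag $(v,\ell)$, accepted or not, \emph{usable} if both of the following hold:
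\begin{itemize}
\item $R$ is not full at $(v,P_\ell(v))$;
\item either $e(\ell)=\infty$, or $\partial_z^{(e(\ell))}R$ is nonzero at $(v,P_\ell(v),h_\ell)$.
\end{itemize}
Each such line has at least $q-b-4D\ge q/2$ usable flags.

Fix $v$, and let $W_v(z,w)=R(v,z,w)$. The usable flags at $v$ give points $(P_\ell(v),h_\ell^M)$ with distinct second coordinates, to which Lemma~\ref{tangent} applies. At such a point, the number $e$ in that lemma equals $e(\ell)$. Let $\tau_\ell$ be the least weight of a usable flag on $\ell$. Summing over all $v$ gives $\frac q2\sum_\ell\tau_\ell\le5knq^2$. Hence
\begin{equation}\label{tau}
M\sum_\ell\tau_\ell\le10kbq\le Dq^2/10 .
\end{equation}

\paragraph{Step 3: few accepted flags lie over $S$.}
Consider only lines that are not special.

First let $q=p$, so that $M=1$. Let $\ell$ have $a_\ell$ accepted points in $S$. By Contact, at each usable flag of $\ell$ the polynomial $W_v(P_\ell(v),\cdot)$ vanishes at $h_\ell$ to order at least $a_\ell-2D$. Lemma~\ref{tangent}(i) gives $a_\ell\le2D+k+\tau_\ell\le3D+\tau_\ell$.

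Now let $q>p$, so that $n<p\le\sqrt q\le D$. Here repeated components of $W_v$ need more care. For $v\in S$, let $e(v)\ge1$ be the multiplicity of $z-f(v)$ as a factor of $W_v$, with $e(v)=\infty$ if $W_v=0$.

Suppose an accepted flag $(v,\ell)$ has $e(v)<e(\ell)$. Then $h_\ell^M$ is a root of the nonzero polynomial $\partial_z^{(e(v))}W_v(f(v),\cdot)$. So there are at most $nq^2\le Dq^2$ such flags.

Let $a_\ell$ count the other accepted points $v\in S$ on $\ell$, those with $e(v)\ge e(\ell)$. Suppose $a_\ell>2D$. Then $R$ vanishes along $\ell$, so $e(\ell)\ge1$. For each $j<e(\ell)$, the polynomial $\partial_z^{(j)}R$ is full at all $a_\ell$ points. Apply Contact to each of these polynomials, and note that $w-h_\ell^M=(h-h_\ell)^M$. It follows that the hypothesis of Lemma~\ref{tangent}(ii) holds at every usable flag of $\ell$, with $\nu=\lceil(a_\ell-2D)/M\rceil$. Therefore
\[ a_\ell\le2D+M(\tau_\ell+1)\le3D+M\tau_\ell . \]

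In both cases, sum over $\ell$, use (\ref{tau}), and add the flags set aside. At most $5Dq^2$ accepted flags have their point in $S$.

\paragraph{Step 4: the surface $A=0$.}
Let $A_i$ be the distinct irreducible factors of $A$, and let $D_i=\wt A_i$, so that $\sum D_i\le2D$. Assign each point $v$ of the domain outside $S$ to a factor with $A_i(v,f(v))=0$.

If $A_i$ does not vanish along $\ell$, then $\ell$ has at most $D_i$ accepted points assigned to $A_i$. Discard these flags, at most $2Dq^2$ in all.

Suppose $A_i$ is not a scalar multiple of any $z-G$ with $\deg G\le d$. Let $B_i=\partial_zA_i$ if this is nonzero. Otherwise let $B_i$ be a nonzero partial derivative in $x$ or $y$. One exists, because an irreducible polynomial over $F$ is not a $p$th power.

We claim that if $B_i(v,f(v))\ne0$, then at most $D_i$ remaining accepted flags have the point $v$.
\begin{itemize}
\item If $\partial_zA_i=0$, each of their slopes satisfies $\partial_xA_i+h\,\partial_yA_i=0$ at $(v,f(v))$. So there is at most one.
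\item Otherwise, by Hensel's lemma, $A_i=0$ has a unique power series solution $z=Z(x,y)$ around $v$ with $Z(v)=f(v)$. It restricts to $P_\ell$ on each of the lines in question, and so does its truncation $G$ at degree $d$. The polynomial $A_i(x,y,G)$ has degree at most $D_i$. If it vanished on more than $D_i$ lines, then $z-G$ would divide $A_i$, a contradiction.
\end{itemize}
So these points account for at most $2Dq^2$ flags.

It remains to treat points with $B_i(v,f(v))=0$. A line along which $B_i$ does not vanish has at most $D_i$ such accepted points, for a total of at most $2Dq^2$ flags. By B\'ezout's theorem over $F(x)$, at most $2D_i\deg_zA_i$ lines have both $A_i$ and $B_i$ vanishing along them. Over all $i$, these lines carry at most $4kDq\le Dq^2$ flags.

Altogether we have discarded at most $13Dq^2$ flags, which is at most a $13\eta$ fraction. Every other accepted flag $(v,\ell)$ has $v$ assigned to a factor $z-G_v$ that vanishes along $\ell$. That is, $P_\ell=G_v|_\ell$. There are at most $2D/d\le2\eta/\rho$ such factors.

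Finally, drop from the list the polynomials whose agreement with $f$ is less than $\eta$. By Lemma~\ref{sample}, this makes at most a further $3\eta$ fraction of flags bad.
\end{proof}

\section{Conclusions}

Corollary~\ref{tight} follows from Theorem~\ref{upper} and parts (a) and (b) of Theorem~\ref{lower}. It remains to derive the statement about codes.

\begin{proof}[Proof of Corollary~\ref{ltc}]
Let $f(v)$ be the most common value of $P_\ell(v)$ over lines through $v$. The lines test accepts $f$ and the table at least as often as the two-line test accepts the table. If $C'$ is large, (\ref{list}) then gives $\E_\ell[\alpha_{i(\ell)}]>1/2+2\rho$.

Order the list so that $\alpha_1$ is largest. Then $\alpha_1>1/2$, and $\alpha_i\le1+\rho-\alpha_1$ for $i>1$. Let $\beta$ be the fraction of lines labelled $1$. We get
\[ \tfrac12+2\rho<\beta\alpha_1+(1-\beta)(1-\alpha_1)+\rho=\tfrac12+\rho+\tfrac12(2\beta-1)(2\alpha_1-1). \]
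So $\beta>1/2+\rho$, and the table is at distance less than $1/2-\rho$ from the table of $G_1$.
\end{proof}

Two questions remain open.
\begin{enumerate}
\item Is $\Delta(q,d)=O(\sqrt\rho+q^{-1/3})$ over every finite field? By Theorem~\ref{lower}(c), a proof would have to use more than the small bias of the set of directions.
\item Does $\Delta(q,d)=O(\sqrt\rho)$ hold for $q=2^s$ with $s$ prime? Theorem~\ref{lower}(a) needs a subfield of index three.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AS} S.~Arora and M.~Sudan. Improved low-degree testing and its applications. \emph{Combinatorica} 23, 2003.
\bibitem{BCIKS} E.~Ben-Sasson, D.~Carmon, Y.~Ishai, S.~Kopparty and S.~Saraf. Proximity gaps for Reed--Solomon codes. FOCS 2020.
\bibitem{BKR} E.~Ben-Sasson, S.~Kopparty and J.~Radhakrishnan. Subspace polynomials and limits to list decoding of Reed--Solomon codes. \emph{IEEE Trans.\ Inform.\ Theory} 56, 2010.
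\bibitem{BSVW} E.~Ben-Sasson, M.~Sudan, S.~Vadhan and A.~Wigderson. Randomness-efficient low degree tests and short PCPs via epsilon-biased sets. STOC 2003.
\bibitem{FS} K.~Friedl and M.~Sudan. Some improvements to total degree tests. ISTCS 1995.
\bibitem{HKKSS} P.~Harsha, S.~Kopparty, M.~Kumar, R.~Saptharishi and M.~Sudan. On derandomizing the line-point low-degree test. arXiv:2611.09183.
\bibitem{HKSS} P.~Harsha, M.~Kumar, R.~Saptharishi and M.~Sudan. An improved line-point low-degree test. arXiv:2311.12752.
\bibitem{KTZ} S.~D.~Kominers, J.~Thaler and K.~Z.~Zheng. Improved soundness for the line-versus-point test. Preprint, 2026. Cited from memory.
\bibitem{Lew} M.~Lewko. Preprint on the Szemer\'edi--Trotter theorem over arbitrary fields, 2026. Cited from memory.
\bibitem{Pol} O.~Polverino. Linear sets in finite projective spaces. \emph{Discrete Math.} 310, 2010.
\bibitem{RS} R.~Rubinfeld and M.~Sudan. Robust characterizations of polynomials with applications to program testing. \emph{SIAM J.\ Comput.} 25, 1996.
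\end{thebibliography}

\end{document}
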